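# Testing Minor-Closed Properties Without a Degree Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that planarity, and every other minor-closed property, is testable in arbitrary graphs with $2^{\mathrm{poly}(1/\varepsilon)}$ queries. It suffices that the tester can sample edges, or that it knows the number of edges and the average degree is $\Omega(1)$. We also prove that on minor-free graphs of unbounded degree, the distance to any monotone property can be estimated to within $\varepsilon n$ edges with a number of queries independent of $n$. In particular, $H$-freeness is tolerantly testable on these graphs for every $H$ and all thresholds $\varepsilon_1<\varepsilon_2$. Both results come from a new partition oracle, which gives local access to a subgraph of bounded treedepth containing almost all edges. Finally, we show that some properties of planar graphs require $n^{1-\gamma}$ queries, for every $\gamma>0$.

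## 1. Introduction

The input is a simple graph $G$ on $\{1,\dots,n\}$ with $m\ge1$ edges. The algorithm knows $n$ and may query the degree or the $i$-th neighbor of any vertex.

A property $\mathcal P$ is *monotone* if it is closed under taking subgraphs. We assume that it contains all edgeless graphs, since otherwise it is finite. Let $\operatorname{dist}(G,\mathcal P)$ be the least number of edge changes that put $G$ in $\mathcal P$, divided by $m$. Throughout, $0<\varepsilon\le1/2$.

### 1.1 Previous results

**Bounded degree.** Benjamini, Schramm and Shapira [BSS] proved that every minor-closed property is testable with a constant number of queries. Partition oracles [HKNO, LR, KSS] give local access to a partition of a minor-free graph into pieces of constant size, and the query bound is now polynomial in $1/\varepsilon$ and the maximum degree [KSS]. Newman and Sohler [NS] proved that every property of bounded-degree minor-free graphs is testable.

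**Unbounded degree, with a promise.** If the input is promised to exclude a minor, there are constant-query one-sided testers for bipartiteness [CMOS], for $H$-freeness [CS], and for every monotone property [EN]. One-sided testability under a degeneracy promise is characterized in [LLNR]. These testers need only random neighbors, but they are not tolerant. They also cannot check minor-freeness itself: a high-girth expander is far from planar and has no small nonplanar subgraph. To our knowledge, no sublinear tester for planarity was known in general graphs.

**Tolerant testing.** Levi and Meiri [LM] distinguish graphs that are $\varepsilon$-close to $H$-free from graphs that are $(1+\eta)|E(H)|\varepsilon$-far. Their tester knows $m$, has complexity polynomial in the arboricity, and requires $H$ to be 2-connected of radius 1. Bounded arboricity cannot suffice for all $H$, because $C_4$-freeness then needs $\Omega(n^{1/4})$ queries [ELR]. Levi and Shoshan [LS] estimate the distance to Hamiltonicity in minor-free graphs.

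**Arbitrary properties.** Every property of forests [KY] and of outerplanar graphs [BKN] is testable with $\operatorname{polylog} n$ queries. These results use local decompositions with one high-degree vertex per piece. As Peng and Yu [PY] point out, the planar graph $K_{2,n}$ has no such decomposition.

### 1.2 New results

Call a monotone property *tame* if every subgraph-minimal graph outside it is a subdivision of one of finitely many graphs. Bipartiteness and $H$-freeness are tame. So is every minor-closed property: it has finitely many excluded minors [RS], and containing a given minor is equivalent to containing a subdivision of one of finitely many graphs.

Below, $q(\varepsilon)$ denotes a bound independent of $G$, and **$q(\varepsilon)=2^{\mathrm{poly}(1/\varepsilon)}$ whenever $\mathcal P$ is tame**. Constants and polynomials may depend on $\mathcal P$ and on the excluded minor. Algorithms succeed with probability at least $2/3$.

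**Theorem 1 (testing without a promise).** Let $\mathcal P$ be a monotone property whose members exclude a fixed minor, for example any proper minor-closed property. There is $\delta=\varepsilon^{O(1)}$ such that, for an arbitrary graph $G$, one can distinguish $\operatorname{dist}(G,\mathcal P)\le\delta$ from $\operatorname{dist}(G,\mathcal P)\ge\varepsilon$ with

- (a) $q(\varepsilon)$ queries, if a query may also request a uniformly random edge;
- (b) $q(\varepsilon)(1+n/m)$ queries, if $m$ is given;
- (c) $q(\varepsilon)\sqrt n$ queries, if it is known only that $m\ge n/2$.

For planarity, the factor $\sqrt n$ in (c) is necessary.

**Theorem 2 (distance estimation).** Fix $h$ and any monotone property $\mathcal P$. For $K_h$-minor-free $G$, the number of edge deletions needed to reach $\mathcal P$ can be estimated to within $\varepsilon n$ with $q(\varepsilon)$ degree and neighbor queries. It can be estimated to within $\varepsilon m$ with the resources of (a), (b) or (c).

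On minor-free graphs, this removes both the factor $|E(H)|$ and the restriction on $H$ from [LM]. It also estimates the maximum cut of any planar graph to within $\varepsilon n$ with $2^{\mathrm{poly}(1/\varepsilon)}$ queries.

The *treedepth* of a graph is the least height, counted in vertices, of a rooted forest on its vertex set in which every edge joins an ancestor to a descendant. Two nodes of a rooted tree are *comparable* if they are equal or one is an ancestor of the other.

**Theorem 3 (treedepth oracle).** Fix $h$. There is an oracle that, for every graph $G$ and every random seed, defines a rooted tree of depth $\mathrm{poly}(1/\varepsilon)$ whose nodes carry disjoint *bags* of at most $\mathrm{poly}(1/\varepsilon)$ vertices. Given $v$, it makes $2^{\mathrm{poly}(1/\varepsilon)}$ degree and neighbor queries. It then returns the bags on the path from the root to the bag of $v$, or reports that $v$ has no bag.

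The edges with ends in comparable bags form a graph of treedepth $\mathrm{poly}(1/\varepsilon)$. If $G$ is $K_h$-minor-free, the expected number of other edges is at most $\varepsilon m$.

The last theorem shows that Theorem 2 cannot hold for arbitrary properties, and that the theorems of [NS, KY, BKN] do not extend to all planar graphs.

**Theorem 4.** For every $\gamma>0$ there are $\varepsilon>0$ and a graph property whose $\varepsilon$-testing requires $\Omega(n^{1-\gamma})$ queries for infinitely many $n$. This holds for planar inputs of treewidth 2 with $m=n$, even with pair queries and random edges.

### 1.3 Method and credit

We partition the graph into clusters that may be huge, but can be sampled by a short random walk from a center (Section 2). We remove the few highest-degree vertices of each cluster and repeat. The main difficulty is to finish before the repeated partitioning has cut too many edges. Section 3 achieves this with a nested schedule of accuracies. Section 4 makes the construction local, and Section 5 estimates distances from a recursive sample.

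The *existence* of bounded-treedepth subgraphs containing almost all edges is known [DS, EN], with polynomial bounds [HLMR]. Our contribution is to find and use them with a constant number of queries. Star contraction comes from [CHW, LR]. The nested schedule is inspired by Dvořák's Baker game [Dv]. The sampling analysis uses the compression idea of Littlestone and Warmuth [LW].

Besides standard probabilistic and spectral inequalities, we use two facts.

- **(F1)** [Ma] For each $h$ there is $a\ge1$ such that every $K_h$-minor-free graph has an orientation with out-degrees at most $a$.
- **(F2)** [Di; see also EN] For any $\mathcal P$ and $D$, only finitely many subgraph-minimal graphs outside $\mathcal P$ have treedepth at most $D$.

Fix $h\ge3$ and the corresponding $a$. Call $G$ *$\delta$-good* if deleting at most $\delta m$ *bad* edges leaves a $K_h$-minor-free graph $G_0$. We always write $d(v)$ for the degree in $G$, and $\operatorname{vol}(S)=\sum_{v\in S}d(v)$. Let $V$ be the set of non-isolated vertices.

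## 2. Anchored clusters

A *cluster* is a set $C\subseteq V$ with a *center* $c\in C$. For $f:C\to\mathbb R$, put
$$\mathcal E_C(f)=\sum_{uv\in E(G[C])}(f(u)-f(v))^2 .$$
For $\Lambda\ge1$, the cluster is *$\Lambda$-anchored* if
$$\sum_{v\in C}d(v)\,(f(v)-f(c))^2\le\Lambda\,\mathcal E_C(f)\qquad\text{for all } f. \tag{1}$$

The *walk in $C$* stays put with probability $1/2$. Otherwise it picks a uniform neighbor in $G$, and moves there if that neighbor lies in $C$. It is reversible with respect to $\pi_C(v)=d(v)/\operatorname{vol}(C)$.

**Lemma 5.** Let $C$ be $\Lambda$-anchored.

1. $\operatorname{vol}(C)\le2\Lambda d(c)$.
2. After $\ell$ moves from $c$, the walk is within total variation distance $\sqrt{2\Lambda}\,e^{-\ell/(2\Lambda)}$ of $\pi_C$.
3. A walk of $\ell$ moves started from $\pi_C$ misses $c$ with probability at most $e^{-\ell/(2\Lambda)}$.

*Proof.* For part 1, apply (1) to the indicator of $C\setminus\{c\}$.

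The transition matrix $P$ is self-adjoint and positive semidefinite for $\langle f,g\rangle=\sum_v d(v)f(v)g(v)$, and $\langle f,f-Pf\rangle=\mathcal E_C(f)/2$. The variance of $f$ is at most its mean square deviation from $f(c)$. So (1) gives a spectral gap of at least $1/(2\Lambda)$. Together with $\pi_C(c)\ge1/(2\Lambda)$, this gives part 2.

Let $P'$ be $P$ without the row and column of $c$. By (1), its eigenvalues lie in $[0,1-1/(2\Lambda)]$. The probability in part 3 equals $\langle\mathbf 1,(P')^\ell\mathbf 1\rangle/\operatorname{vol}(C)$. ∎

### The procedure Refine($\eta$)

Let $0<\eta\le1/2$, and set
$$\beta=\frac1{64a},\qquad I=\lceil32a\ln(1/\eta)\rceil,\qquad \Lambda(\eta)=\frac{(8/\beta)^I}{\eta}=\eta^{-O(1)} .$$

The input is a family of disjoint subsets of $V$, called *parts*. The procedure maintains a partition of each part into clusters, starting from singletons. An edge is *crossing* if it joins different clusters of the same part.

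Let $b(v)$ be the current number of crossing edges at $v$, and put $w(v)=b(v)+\eta d(v)$ and $w(A)=\sum_{v\in A}w(v)$. Let $e(A,B)$ count the crossing edges between clusters $A$ and $B$. Put $M(A)=\max_B e(A,B)$, which is zero if $A$ has no crossing edge.

There are $I$ rounds. In each round, every cluster $A$ either proposes another cluster of its part or abstains. Its decision must be *legal*:

- a proposed $B$ satisfies $e(A,B)\ge\beta w(A)$;
- if $M(A)\ge4\beta w(A)$, then $A$ proposes some $B$ with $e(A,B)\ge M(A)/2$.

A legal decision always exists, and any legal decisions may be used. Next, every cluster tosses a fresh fair coin. If $A$ has heads and its proposed cluster $B$ has tails, then $A$ merges into $B$, which keeps its center. Edges that are crossing after the last round are *cut*.

**Lemma 6.** In every graph, all clusters arising in Refine($\eta$) are $\Lambda(\eta)$-anchored. If $G$ is $\delta$-good with $\delta\le1/(4\Lambda(\eta))$, the expected number of cut edges is at most $2\eta m$.

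*Proof.* We show that after $i$ rounds, every cluster $A$ with center $c_A$ satisfies
$$S_A(f):=\sum_{v\in A}w(v)(f(v)-f(c_A))^2\le\lambda_i\,\mathcal E_A(f),\qquad\lambda_i=(8/\beta)^i. \tag{2}$$
Since $w\ge\eta d$, this gives the first assertion. For singletons the left side is zero.

Suppose a family of clusters $A$ merges into $B$, forming $C$. Use the weights from before the merge, and normalize $f(c_B)=0$. By legality,
$$\beta w(A)f(c_A)^2\le3\sum_{\substack{xy\in E(G)\\x\in A,\ y\in B}}\Big[(f(c_A)-f(x))^2+(f(x)-f(y))^2+f(y)^2\Big].$$
Sum over $A$. A vertex $v$ meets at most $b(v)\le w(v)$ of these edges, so the first and third terms total at most $\sum_AS_A+S_B$. By (2),
$$\beta\sum_Aw(A)f(c_A)^2\le3\lambda_i\,\mathcal E_C(f).$$
Therefore
$$\sum_{v\in C}w(v)f(v)^2\le S_B+\sum_A\big(2S_A+2w(A)f(c_A)^2\big)\le(2+6/\beta)\lambda_i\,\mathcal E_C(f).$$
Merging only decreases $w$, so (2) follows for $i+1$.

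For the second assertion, consider a round that starts with $W\ge\eta m$ crossing edges. The *core* of $A$ is the component of $c_A$ in $G_0[A]$. Apply (2) to the indicator of the complement of the core. This shows that the vertices outside cores have total weight at most $\lambda_I\delta m$. So at most $(\lambda_I+1)\delta m\le W/2$ crossing edges are bad or have an end outside the cores.

Contracting the cores gives a minor of $G_0$. Orienting this minor by (F1) shows that $\sum_AM(A)\ge W/(2a)$.

We also have $\sum_Aw(A)\le2W+2\eta m\le4W$. Hence clusters with $M(A)<4\beta w(A)$ contribute at most $W/(4a)$ to $\sum_AM(A)$. The values $e(A,B)$ of the proposals therefore sum to at least $W/(8a)$.

Each proposal is carried out with probability $1/4$, and different merges absorb disjoint sets of edges. So the expected decrease in $W$ is at least $W/(32a)$. As $W$ never increases, the expectation of $W\cdot\mathbf 1[W\ge\eta m]$ after $I$ rounds is at most $(1-1/(32a))^Im\le\eta m$. ∎

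## 3. The hierarchy

Fix $0<\zeta\le1/2$. Put $N_0=1$, and for $k=0,\dots,h$ define
$$\eta_k=\zeta/N_k^2,\qquad \ell_k=\lceil2\Lambda(\eta_k)\ln(1/\eta_k)\rceil,\qquad N_{k+1}=N_k\ell_k .$$
Note that $\ell_k\ge2$. Set
$$T=\sum_{k=0}^hN_k,\quad\Lambda=\Lambda(\eta_h),\quad R=\frac{4aT^2}{\zeta},\quad D=\lceil2\Lambda RT\rceil,\quad\delta=\min\Big\{\frac1{4\Lambda},\frac\zeta T\Big\}.$$
Since $h$ is fixed, $T,\Lambda,R,D$ and $1/\delta$ are polynomial in $1/\zeta$.

The *schedule* is the ordered tree with depths $0,\dots,h$ in which every node of depth $k<h$ has $\ell_k$ children. Number its nodes $1,\dots,T$ in preorder and call them *steps*. There are $N_k$ steps of depth $k$. The *block* of step $t$ consists of $t$ and its descendants, and is an interval of steps starting at $t$.

Begin with the single part $V$. For $t=1,\dots,T$, do the following, where $k$ is the depth of $t$ in the schedule.

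1. Run Refine($\eta_k$) on the current parts. The resulting clusters are the *step-$t$ clusters*.
2. From each such cluster $C$, with center $c$, remove the *bag*
$$B=\{v\in C:\ d(v)\ge d(c)/R\}.$$
The nonempty sets $C\setminus B$ are the new parts.

Let $\rho(v)$ be the step at which $v$ is removed. If $v$ is never removed, put $\rho(v)=\infty$ and call it *leftover*.

The clusters of all steps form a rooted tree, the *hierarchy*. Its root is $V$ with an empty bag, and its level $t$ consists of the step-$t$ clusters. Let $G'$ be the spanning subgraph of $G$ whose edges have their ends in comparable bags. An edge belongs to $G'$ unless it is cut at some step or has a leftover end.

By Lemma 5, every bag has at most $2\Lambda R$ vertices. Thus **$G'$ has treedepth at most $D$, for every input graph**.

**Proposition 7.** If $G$ is $\delta$-good, then $\mathbb E\,|E(G)\setminus E(G')|\le20\zeta m$.

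We will show that a typical leftover vertex would lie in a configuration that is rare in minor-free graphs. Call $F\subseteq V$ *exceptional* if $|F|\le T$, the graph $G_0[F]$ is connected, and $F$ has at least $h$ neighbors $z$ in $G_0$ with $d(z)\ge R\max_{v\in F}d(v)$.

**Lemma 8.** Some set $Y$ with $\operatorname{vol}(Y)\le(4aT/R)\cdot2m$ meets every exceptional set.

*Proof.* For $j\ge0$, let $Z_j=\{z:d(z)\ge R2^j\}$. Take a maximal family of disjoint exceptional sets whose largest degree lies in $[2^j,2^{j+1})$. Each of them avoids $Z_j$ and has at least $h$ neighbors in it.

We build a minor of $G_0$ on the vertex set $Z_j$, starting with no edges and processing the sets one at a time. Each set has two neighbors in $Z_j$ that are not yet adjacent, since otherwise we would have a $K_h$ minor. Use the set to add an edge between them. By (F1), the family has at most $a|Z_j|$ members.

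Let $Y$ be the union of all these sets, over all $j$. By maximality it meets every exceptional set. Moreover,
$$\operatorname{vol}(Y)\le\sum_jaT2^{j+1}|Z_j|=2aT\sum_z\ \sum_{j:\,2^j\le d(z)/R}2^j\le\frac{4aT}{R}\cdot2m.\qquad∎$$

*Proof of Proposition 7.* By Lemma 6, the steps of depth $k$ together cut at most $2\zeta m/N_k$ edges in expectation. The total over all depths is at most $4\zeta m$. The total over depths greater than $k$ is at most $4\zeta m/N_{k+1}$.

After constructing the hierarchy, choose a vertex $X$ with probability $d(X)/(2m)$. It suffices to show that $\Pr[X\text{ is leftover}]\le8\zeta$, because the expected leftover volume is then at most $16\zeta m$.

For every step $t\le\rho(X)$ of depth $k<h$, run a walk $\omega_t$ of $\ell_k$ moves from $X$ in its step-$t$ cluster. These walks are used only in the analysis, and have at most $T-1$ moves in total. Conditional on the hierarchy and on its cluster, each walk is stationary. So, conditional on the hierarchy, a given move ends at $v$ with probability at most $d(v)/(2m)$, and traverses a given edge with probability at most $1/(2m)$.

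Consider four events.

- *Some walk misses the center of its cluster.* By Lemma 5, this has probability at most $\sum_kN_k\eta_k\le2\zeta$.
- *Some $\omega_t$ traverses an edge that is cut later in the block of $t$.* The blocks of the steps of depth $k$ are disjoint, and their later steps have depth greater than $k$. So this has probability at most
$$\sum_{k<h}\frac{\ell_k}{2m}\cdot\frac{4\zeta m}{N_{k+1}}=\sum_{k<h}\frac{2\zeta}{N_k}\le4\zeta .$$
- *Some walk traverses a bad edge.* This has probability at most $T\delta\le\zeta$.
- *Some walk meets $Y$.* This has probability at most $T\cdot4aT/R=\zeta$.

Suppose that $X$ is leftover and none of these events occurs. We derive a contradiction.

Choose steps $t_0<t_1<\dots<t_h$ as follows, starting with $t_0=1$. For $k<h$, the walk $\omega_{t_k}$ contains $X$ and the center of its cluster, and that center is removed at step $t_k$. The walk has at most $\ell_k-1$ other vertices, while $t_k$ has $\ell_k$ children. So we can choose a child $t_{k+1}$ during whose block no vertex of $\omega_{t_k}$ is removed.

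Let $z_k$ be the first vertex of $\omega_{t_k}$ with $\rho(z_k)<t_{k+1}$. It exists because the walk hits the center. Since $t_k\le\rho(z_k)<t_{k+1}$, the vertices $z_0,\dots,z_{h-1}$ are distinct.

Let $F_k$ be the set of vertices preceding $z_k$ on the walk, and let $F=\bigcup_{k<h}F_k$. No vertex of $F_k$ is removed before or during the block of $t_{k+1}$, and that block contains $t_h$. Hence $\rho(v)>t_h$ for all $v\in F$. Every $F_k$ contains $X$, so $F$ is connected in $G_0$. It has at most $T$ vertices, and it is adjacent in $G_0$ to every $z_k$.

No edge traversed by $\omega_{t_k}$ is cut at or before step $t_h$. Consequently $F$ lies in the step-$t_h$ cluster of $X$, and $z_k$ lies in the bag of the step-$\rho(z_k)$ cluster of $X$.

Let $c$ be the center of the step-$t_h$ cluster of $X$. At step $\rho(z_k)$, the vertices $z_k$ and $c$ were in the same cluster, and $z_k$ was removed while $c$ was not. So $d(z_k)>d(c)$. Every $v\in F$ survives step $t_h$, so $d(v)<d(c)/R$. Thus $F$ is exceptional and avoids $Y$, contradicting Lemma 8. ∎

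## 4. Local implementation

A *token of $C$* is an ordered pair $(v,u)$ with $v\in C$ and $vu\in E(G)$. There are $\operatorname{vol}(C)$ of them. A *stage* is one round of Refine or one removal of bags. There are $J=\mathrm{poly}(1/\zeta)$ stages.

Give each pair (vertex, stage) an independent random *tape*. The merging coins are separate and independent. Fix an integer $Q$. At each stage, the center $c$ of a cluster $C$ uses its tape to run $Q$ independent walks in $C$, each of $Q$ moves from $c$. It then picks a uniform neighbor of each endpoint, obtaining $Q$ tokens.

If $C$ is $\Lambda$-anchored, these tokens are jointly within total variation distance $Q\sqrt{2\Lambda}\,e^{-Q/(2\Lambda)}$ of independent uniform tokens of $C$. We describe the center's decision and analyze it for uniform tokens.

**Merging rounds.** Classify a token $(v,u)$ by the cluster of $u$ if $vu$ is crossing, and as null otherwise. Class $B$ has probability $e(C,B)/\operatorname{vol}(C)$, and $w(C)/\operatorname{vol}(C)=\eta+1-\Pr[\text{null}]$.

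Put $\gamma=\beta\eta/4$. Order the classes and apply the Dvoretzky–Kiefer–Wolfowitz inequality. Except with probability $2e^{-Q\gamma^2/2}$, the empirical frequencies estimate all these ratios to within $\gamma$.

The center proposes the cluster with the largest estimate, provided that this estimate is at least $2\beta$ times the estimate of $w(C)/\operatorname{vol}(C)$. Since $\gamma\operatorname{vol}(C)\le\beta w(C)/4$, accurate estimates have two consequences:

- a proposed $B$ satisfies $e(C,B)\ge\beta w(C)$ and $e(C,B)\ge M(C)-\beta w(C)/2$;
- a proposal is made whenever $M(C)\ge4\beta w(C)$.

So the decision is legal.

**Bags.** The center takes as its bag itself and all sampled endpoints $v$ with $d(v)\ge d(c)/R$. Call this decision legal if it gives the true bag. Each vertex of the true bag has $\pi_C$-mass at least $1/(2\Lambda R)$. So the decision is illegal with probability at most $2\Lambda Re^{-Q/(2\Lambda R)}$.

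It follows that there is $Q_0=\mathrm{poly}(1/\zeta)$ such that, for $Q\ge Q_0$, a $\Lambda$-anchored cluster decides illegally with probability at most $e^{-\sqrt Q}$.

Define two processes using the same tapes and coins. The *sampled process* follows these decisions. The *ideal process* applies the same rules to its own clusters, but replaces each illegal decision by a fixed legal one. The ideal process is an instance of Section 3, so its clusters are always $\Lambda$-anchored.

The *state* of a vertex consists of the centers and bags of its clusters in completed steps, together with its current center if it has not been removed. In the sampled process, a state can be computed from $O(Q^2)$ states of the preceding stage and $O(Q^2)$ graph queries. To do so, find the old center, replay its walks using old states to test membership, and read the relevant coins. A final state therefore costs $q_0=Q^{O(J)}$ queries and tape reads. Call this recursive computation an *oracle call*.

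**Lemma 9.** For every graph, an algorithm making at most $r$ adaptive oracle calls receives the states of the ideal process, except with probability at most $Jrq_0e^{-\sqrt Q}$.

*Proof.* Call a tape *faulty* if the ideal process replaces the decision made with it. If the execution reads no faulty tape, then induction on the stage shows that every recursive call returns the ideal state.

Fix a stage $j$, and condition on all randomness except its tapes. The ideal clusters before stage $j$ are now fixed. Whether a stage-$j$ tape is faulty depends only on that tape, and this has probability at most $e^{-\sqrt Q}$. The execution reads at most $rq_0$ such tapes, and each is fresh when first read. Take a union bound over these reads and over $j$. ∎

For any $p>0$, the error in Lemma 9 is at most $p$ for some $Q=\mathrm{poly}(1/\zeta,\log(r/p))$. The parameters of Section 3 do not depend on $Q$.

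*Proof of Theorem 3.* Use the sampled process with $\zeta=\varepsilon/40$. Its tree has depth at most $T$, and its bags have at most $Q+1$ vertices. Two oracle calls determine whether an edge is retained. Choose $Q=\mathrm{poly}(1/\varepsilon)$ so that this answer differs from the ideal one with probability at most $\varepsilon/2$, and apply Proposition 7. ∎

## 5. Estimating the distance

**Proposition 10.** Fix $h$ and a monotone property $\mathcal P$. There are $\delta=\varepsilon^{O(1)}$ and an algorithm with the following guarantee. It uses $q(\varepsilon)$ queries and $q(\varepsilon)$ independent edges from any distribution within total variation distance $\varepsilon/4$ of uniform. With probability at least $0.9$, its output $Z$ satisfies

- $Z\ge\operatorname{dist}(G,\mathcal P)-\varepsilon$, for every $G$;
- $Z\le\operatorname{dist}(G,\mathcal P)+\varepsilon$, if $G$ is $\delta$-good.

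The proof occupies this section. Take $\zeta=\varepsilon/4000$. Until Section 5.4, fix an outcome of the ideal process. Assume that we can access it and can sample uniform tokens of its clusters.

By (F2), the subgraph-minimal graphs outside $\mathcal P$ of treedepth at most $D$ have at most $s$ vertices, for some $s$. If $n<s$, read all of $G$. Otherwise, delete the isolated vertices from these minimal graphs and call the resulting finite family $\mathcal F$. A spanning subgraph of $G'$ is in $\mathcal P$ exactly when it is $\mathcal F$-free.

### 5.1 The estimator

Represent each edge of $G'$ by one token $(v,u)$, where $v$ is the end in the deeper bag. Break ties by vertex number. Call these tokens *usable*, and identify sets of usable tokens with subgraphs of $G'$. For a probability measure $\mu$ on tokens, define
$$\Phi(\mu)=\max\{\mu(K):K\text{ is an }\mathcal F\text{-free set of usable tokens}\}.$$
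Let $Z^*=1-2\Phi(\mu)$, where $\mu$ is uniform on all $2m$ tokens. Then $(1-Z^*)m$ is the largest number of edges in a spanning subgraph of $G'$ that lies in $\mathcal P$. By monotonicity,
$$\operatorname{dist}(G,\mathcal P)\le Z^*\le\operatorname{dist}(G,\mathcal P)+|E(G)\setminus E(G')|/m. \tag{3}$$

For a node $x$ of the hierarchy, let $\Omega_x$ be the tokens of its cluster, and let $\mu_x$ be uniform on $\Omega_x$. Partition $\Omega_x$ into *items*: one item $\Omega_y$ for each child $y$, and a singleton for each remaining token.

For an integer $N$ chosen below, define a random measure $\hat\mu_x$ recursively.

1. Draw $N$ independent tokens from $\mu_x$. Let $\hat p_i$ be the fraction that fall in item $i$.
2. For each child item that was hit, compute its measure $\hat\mu_i$ recursively, with fresh randomness. For each other item that was hit, let $\hat\mu_i$ be the point mass on its token.
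3. Return $\hat\mu_x=\sum_i\hat p_i\hat\mu_i$.

The algorithm outputs $Z=1-2\Phi(\hat\mu_{\rm root})$. It draws at most $2N^{T+1}$ tokens, and computes $\Phi$ by exhaustive search over subsets of the support.

### 5.2 Profiles

We need a bounded description of how a subgraph interacts with the bags above it.

Let $F\in\mathcal F$ and $S\subseteq V(F)$. An *$S$-bridge* is either a single edge inside $S$, or the set of all edges meeting one component of $F-S$.

Let $A\subseteq V$. A *fragment over $A$* is a triple $(F,\varphi,M)$, where $F\in\mathcal F$, the map $\varphi$ is an injection from some $S\subseteq V(F)$ into $A$, and $M$ is a union of $S$-bridges. The fragment *occurs* in an edge set $K$ if $\varphi$ extends to an injection on $S\cup V(M)$ that maps $M$ into $K$ and maps $V(M)\setminus S$ outside $A$.

A *profile over $A$* is a set of fragments that includes all those with $M=\emptyset$. Let $\operatorname{prof}_A(K)$ be the profile of fragments occurring in $K$. Define
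$$\sigma\oplus\tau=\{(F,\varphi,M\cup M'):(F,\varphi,M)\in\sigma,\ (F,\varphi,M')\in\tau\}.$$
This operation is commutative, associative and monotone under inclusion. The smallest profile is its identity, so $\sigma\subseteq\sigma\oplus\tau$. We use three facts.

**(P1)** If $K$ and $K'$ share vertices only in $A$, then $\operatorname{prof}_A(K\cup K')=\operatorname{prof}_A(K)\oplus\operatorname{prof}_A(K')$.

Indeed, in an occurrence in $K\cup K'$, each bridge lies wholly in $K$ or wholly in $K'$. Conversely, an occurrence of $M$ in $K$ and an occurrence of $M'\setminus M$ in $K'$ are disjoint outside $A$, so they combine.

**(P2)** If $A\subseteq A'$, there is a monotone map $\operatorname{proj}$ on profiles with $\operatorname{prof}_A(K)=\operatorname{proj}(\operatorname{prof}_{A'}(K))$.

To define it, put $(F,\varphi,M)$ in $\operatorname{proj}(\tau)$ if $(F,\varphi',M)\in\tau$ for some extension $\varphi'$ that sends a subset of $V(M)\setminus S$ into $A'\setminus A$. Enlarging $S$ only splits bridges, so these triples are fragments.

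**(P3)** $K$ is $\mathcal F$-free exactly when $\operatorname{prof}_\emptyset(K)$ contains no fragment $(F,\emptyset,E(F))$.

Let $\kappa\ge1$ bound the number of fragments over any set of at most $D$ vertices.

If $\mathcal P$ is tame, we can take $\kappa=2^{O(D^2)}$. Indeed, a graph of treedepth at most $D$ has no path on $2^D$ vertices. Since the members of $\mathcal F$ are subdivisions of finitely many fixed graphs, both $s$ and $|\mathcal F|$ are $2^{O(D)}$. There are at most $(s+1)^D$ choices of $\varphi$. Each $F$ has bounded degree and boundedly many components, so it has $O(D)$ bridges for each $S$ of size at most $D$.

### 5.3 Accuracy

Let $A_x$ be the union of the bags of the proper ancestors of $x$, and let $A_x^+$ also include the bag of $x$. Both sets have at most $D$ vertices. For a profile $\sigma$ over $A_x$, define
$$\operatorname{val}_x(\mu,\sigma)=\max\{\mu(K):K\subseteq\Omega_x\text{ usable},\ \operatorname{prof}_{A_x}(K)\subseteq\sigma\},$$
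$$\operatorname{err}_x=\max_\sigma\big|\operatorname{val}_x(\hat\mu_x,\sigma)-\operatorname{val}_x(\mu_x,\sigma)\big|.$$

**Lemma 11.** Let $0<\xi<1$ and $N=\lceil C_0(\kappa/\xi)^3\rceil$, where $C_0$ is a large absolute constant. Every node $x$ at level $t$ satisfies $\mathbb E\operatorname{err}_x\le(T+1-t)\xi$.

*Proof.* Let $p_i$ be the $\mu_x$-mass of item $i$, and let $\mu_i$ be uniform on that item. For a profile $\tau$ over $A_x^+$, let $g_i(\tau)\in[0,1]$ be the largest $\mu_i$-mass of a usable subset $K$ of item $i$ with $\operatorname{prof}_{A_x^+}(K)\subseteq\tau$.

Usable subsets of different items share vertices only in $A_x^+$. So by (P1) and (P2), every probability vector $u$ on items satisfies
$$\operatorname{val}_x\Big(\sum_iu_i\mu_i,\sigma\Big)=\Psi(u,\sigma):=\max\Big\{\sum_iu_ig_i(\tau_i):\operatorname{proj}\Big(\bigoplus_i\tau_i\Big)\subseteq\sigma\Big\}.$$
The same formula holds with $\hat\mu_i$ in place of $\mu_i$. Every child $y$ has $A_y=A_x^+$, so
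$$\big|\operatorname{val}_x(\hat\mu_x,\sigma)-\Psi(\hat p,\sigma)\big|\le\sum_{y\text{ hit}}\hat p_y\operatorname{err}_y .$$
By induction from level $T$, it now suffices to prove
$$\mathbb E\max_\sigma|\Psi(\hat p,\sigma)-\Psi(p,\sigma)|\le\xi. \tag{4}$$

The number of assignments $(\tau_i)$ is unbounded, so we compress them. A *rule* specifies at most $\kappa$ items and a profile for each. Let $\tau^*$ be the sum of these profiles. The rule assigns to every other item $i$ a profile $\tau$ that maximizes $g_i(\tau)$ subject to $\tau^*\oplus\tau=\tau^*$, with fixed tie-breaking. The sum of all assigned profiles is then $\tau^*$.

We claim that $\Psi(\hat p,\sigma)$ is attained by a rule that specifies only sampled items. Take an optimal assignment. Select sampled items one at a time, as long as some unselected sampled item strictly enlarges the sum of the selected profiles. This stops after at most $\kappa$ selections, with sum $\tau^*$. Every remaining sampled item has $\tau^*\oplus\tau_i=\tau^*$. So the rule given by the selected items has at least the same empirical value. It is feasible because $\tau^*\subseteq\bigoplus_i\tau_i$.

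Such a rule is described by at most $\kappa$ positions in the sample and a profile for each. There are at most $(2^{\kappa+1}N)^\kappa$ descriptions. Fix one, and condition on the samples in its positions. The rule is now fixed, and the remaining samples are independent. By Hoeffding's inequality, its values under $\hat p$ and $p$ differ by at most $\xi/4+\kappa/N\le\xi/2$, except with probability $2e^{-(N-\kappa)\xi^2/8}$.

Apply the same bound to one fixed optimizer of $\Psi(p,\sigma)$ for each of the at most $2^\kappa$ profiles $\sigma$. By the choice of $N$, all these estimates hold together with probability at least $1-\xi/2$. In that event, the rules give $\Psi(\hat p,\sigma)\le\Psi(p,\sigma)+\xi/2$, and the fixed optimizers give $\Psi(p,\sigma)\le\Psi(\hat p,\sigma)+\xi/2$. Since $\Psi\in[0,1]$, this proves (4). ∎

### 5.4 Proof of Proposition 10

Take $\xi=\varepsilon/(400(T+1))$. At the root, obtain tokens by orienting the supplied edges at random. The resulting item probabilities $p'_i$ may differ from $p_i$.

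The proof of Lemma 11 applies unchanged with $p'$ at the root. It compares $\hat\mu_{\rm root}$ with $\sum_ip_i'\mu_i$, which is within total variation distance $\varepsilon/4$ of uniform. The function $\Phi$ is 1-Lipschitz in this distance. By (P3) and Markov's inequality, with probability at least $0.98$,
$$|Z-Z^*|\le2(\varepsilon/8+\varepsilon/4)=3\varepsilon/4 .$$
If $G$ is $\delta$-good, Proposition 7 gives $|E(G)\setminus E(G')|\le\varepsilon m/4$ with probability at least $0.98$. Together with (3), these are the required bounds.

It remains to implement the sampling below the root. Every ideal cluster there is $\Lambda$-anchored, whatever $G$ is. By Lemma 5, walks of $\ell=O(\Lambda\log(\Lambda N^{T+1}))$ moves from the centers supply all the tokens with total variation error at most $0.02$.

The algorithm thus makes $r=O(\ell N^{T+1})$ oracle calls. By Lemma 9, for some $Q=\mathrm{poly}(1/\varepsilon,\log r)$, all of them return ideal states with probability at least $0.98$. The total failure probability is below $0.1$.

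The number of queries is at most $rQ^{O(J)}+O(s^2)$, which is independent of $G$. For tame $\mathcal P$, both $\log N$ and $\log s$ are polynomial in $1/\varepsilon$, so this number is $2^{\mathrm{poly}(1/\varepsilon)}$. ∎

## 6. Proofs of Theorems 1 and 2

**Theorem 1(a).** Choose $h$ so that all members of $\mathcal P$ are $K_h$-minor-free. Apply Proposition 10 with accuracy $\varepsilon/3$, and decrease $\delta$ so that $\delta\le\varepsilon/100$. Accept exactly when $Z\le\varepsilon/2$.

Suppose the estimate succeeds. If $\operatorname{dist}(G,\mathcal P)\le\delta$, then $G$ is $\delta$-good and $Z\le\delta+\varepsilon/3<\varepsilon/2$. If $\operatorname{dist}(G,\mathcal P)\ge\varepsilon$, then $Z\ge2\varepsilon/3$.

**Theorem 1(b).** As in [LM], we use the edges that have an end of low degree. Put $\gamma=\varepsilon/100$ and $\theta=\lceil2a/\gamma\rceil$. Call an edge *light* if it has an end of degree at most $\theta$, and let $m'$ be the number of light edges. At most $2m/\theta$ vertices have larger degree. So by (F1), a $\delta$-good graph has $m'\ge(1-\gamma-\delta)m\ge(1-2\gamma)m$.

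A *trial* picks a uniform vertex $v$ and a uniform $i\in\{1,\dots,\theta\}$. If $i\le d(v)\le\theta$, it finds the $i$-th neighbor $u$. It then outputs $uv$, with probability $1$ if $d(u)>\theta$ and with probability $1/2$ otherwise. Every light edge is output with probability exactly $1/(n\theta)$.

By Chebyshev's inequality, $O(1+n\theta/(\gamma^2m))$ trials estimate $m'/m$ to within $\gamma$ with probability $0.99$. Reject if the estimate is below $1-3\gamma$. An accurate estimate never rejects a $\delta$-good graph.

If an accurate estimate passes, then $m'\ge(1-4\gamma)m$. A uniform light edge is then within total variation distance $4\gamma\le\varepsilon/12$ of a uniform edge, and it costs $O(n\theta/m)$ trials in expectation. Run the tester of (a) with these edges. By Markov's inequality, stopping after a sufficiently large multiple of the expected cost adds at most $0.01$ to the error.

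**Theorem 1(c).** The preceding argument needs only an estimate of $m$ within a factor $1\pm\gamma/3$. We recall the estimator of [ERS].

Order the vertices by degree, breaking ties by number. The number $d^+(v)$ of later neighbors of $v$ is at most $\sqrt{2m}$. Pick a uniform vertex $v$ and, if it has one, a uniform neighbor $u$. Let $U=nd(v)$ if $u$ is later than $v$, and $U=0$ otherwise. Then
$$\mathbb EU=m,\qquad \mathbb EU^2=n\sum_vd(v)d^+(v)\le n(2m)^{3/2}.$$
For $m\ge n/2$, the mean of $O(\sqrt n/\gamma^2)$ samples suffices with probability $0.99$.

The lower bound is the standard hidden-clique example. Take a randomly labeled path on $n-\lceil\sqrt n\rceil$ vertices, and let the remaining vertices be either isolated or a clique. The first graph is planar, and the second is $(1/3-o(1))$-far from planar. An algorithm making $o(\sqrt n)$ queries touches the remaining vertices with probability $o(1)$. ∎

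**Theorem 2.** A $K_h$-minor-free graph is $0$-good and has $m'\ge(1-\gamma)m$. Proposition 10 and the procedures above, with $\varepsilon$ decreased by a constant factor, give the estimate to within $\varepsilon m$.

For the estimate to within $\varepsilon n$, recall that $m\le an$, and define $\gamma$ and $\theta$ using accuracy $\varepsilon'=\varepsilon/(4a)$. Then $\mathrm{poly}(1/\varepsilon)$ trials give $\tilde m$ with $|\tilde m-m|\le\varepsilon n/8$, with probability $0.99$.

If $\tilde m\le\varepsilon n/2$, output $0$. Otherwise $m\ge\varepsilon n/4$, so a light edge costs $\mathrm{poly}(1/\varepsilon)$ trials in expectation. Run Proposition 10 with accuracy $\varepsilon'$, capping the number of trials as before. Clip $Z$ to $[0,1]$ and output $Z\tilde m$. The error is at most $\varepsilon'm+\varepsilon n/8<\varepsilon n$. ∎

## 7. Proof of Theorem 4

We encode a long binary string in a planar graph, so that each query reveals at most one bit and Hamming distance survives relabeling.

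Fix an integer $b\ge\max\{3,60/\gamma\}$, and let $k$ be a large multiple of $10$. Put
$$\mathcal T=\{i2^j:b\le i<2b,\ 0\le j<k\},\qquad r=bk/10,\qquad L=(2b)!\,2^k .$$
Then $|\mathcal T|=10r$, and every element of $\mathcal T$ divides $L$.

By Hoeffding's inequality, a random $r$-subset of $\mathcal T$ meets a fixed $r$-subset in more than $r/2$ elements with probability at most $e^{-0.32r}$. Put $g=\lfloor2^{r/3}\rfloor$. We can therefore greedily choose $r$-subsets $S_{i,0},S_{i,1}$, for $1\le i\le g$, whose pairwise intersections have size at most $r/2$.

**The encoding.** The *gadget* of an $r$-set $S$ has a center adjacent to $rL$ *middle* vertices. For each $t\in S$, take a separate set of $L$ middle vertices and split it into groups of size $t$. Give each group a new common neighbor, its *tip*. Add isolated vertices to reach $2rL$ vertices. The gadget has $2rL$ edges. It consists of graphs $K_{2,t}$ glued at the center, so it is planar and has treewidth 2.

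For $x\in\{0,1\}^g$, let $G_x$ be the disjoint union of the gadgets of the sets $S_{i,x_i}$, placed on fixed ranges of vertex numbers. Then $n=m=2rLg$. Since $n/g=O_b(k2^k)$ and $g=\lfloor2^{bk/30}\rfloor$, we have $g\ge n^{1-\gamma}$ for large $k$. Any degree, neighbor, pair or random-edge query to $G_x$ can be answered by reading at most one bit of $x$.

**Distance is preserved.** Suppose $x$ and $y$ differ in at least $\varepsilon_0g$ positions, and $\Delta$ edge changes turn $G_x$ into a graph $\tilde G$ isomorphic to $G_y$. Call a vertex *stable* if at most $d(v)/(8b)$ changes involve it, where $d$ is the degree in $G_x$. The unstable vertices have total degree at most $16b\Delta$.

All positive degrees in both graphs lie in $\{2,rL\}\cup\mathcal T$, and distinct values in this set differ by a factor of at least $2b/(2b-1)$. So a stable vertex keeps its degree. A stable middle vertex also keeps both of its edges.

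Consider a position with $x_i\ne y_i$. Its gadget in $G_x$ has $rL$ center–middle–tip paths. Suppose such a path is entirely stable and its tip has degree $t$. Then it is also a center–middle–tip path in $\tilde G$, so $t$ belongs to the set $S'$ of the gadget of $\tilde G$ with that center.

The set $S_{i,x_i}$ does not occur in $G_y$, so $|S'\cap S_{i,x_i}|\le r/2$. Hence at least $rL/2$ paths of the gadget contain an unstable vertex. A vertex $v$ lies on at most $d(v)$ such paths. Therefore $16b\Delta\ge\varepsilon_0g\cdot rL/2$, that is,
$$\Delta/m\ge\varepsilon_0/(64b). \tag{5}$$

**The property.** By the Gilbert–Varshamov bound, there is a linear code $\mathcal C\subseteq\{0,1\}^g$ of dimension $\lfloor g/2\rfloor$ whose dual has minimum distance at least $c_0g$, for an absolute constant $c_0>0$. Any fewer than $c_0g$ coordinates of a random codeword are independent and uniform. So fewer than $c_0g$ adaptive queries cannot distinguish it from a uniform string. For a small absolute constant $\varepsilon_0>0$, a uniform string has distance at least $\varepsilon_0g$ from $\mathcal C$ with probability $1-o(1)$.

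Let the property consist of all graphs isomorphic to some $G_y$ with $y\in\mathcal C$, over all large $k$. Different values of $k$ give different values of $n$. By (5), testing this property with $\varepsilon=\varepsilon_0/(65b)$ requires $\Omega(g)=\Omega(n^{1-\gamma})$ queries. ∎

## 8. What remains open

For tame properties our bounds are exponential in $\mathrm{poly}(1/\varepsilon)$, although the treedepth in Theorem 3 is polynomial. We do not know whether $\mathrm{poly}(1/\varepsilon)$ queries suffice for minor-closed properties in Theorem 1(a), as they do for bounded degree [KSS]. For a general monotone property, our algorithm has the finite family $\mathcal F$ built in, and its query bound depends on that family.
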